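# Infinitely many disjoint exact Lagrangians in a Weinstein domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $2n\ge 12$ we construct a Weinstein domain that contains infinitely many pairwise disjoint closed exact Lagrangian submanifolds. A variant of the construction gives infinitely many Lagrangian spheres, any two of which meet in exactly two points.

**Contents.** 1. Introduction. 2. Branched cotangent bundles. 3. The skeleton. 4. Separating the sheets. 5. Lagrangian spheres.

## 1. Introduction

Since Seidel's work on Dehn twists [Sei03], configurations of closed Lagrangians have been the main source of symmetries of Fukaya categories. Mak and Wu [MW] computed the twist along a spherical space form $P$ in a Liouville manifold. Their formula shows that it fixes every object that is Floer-orthogonal to $P$ with its universal local system. One would like to know how many Lagrangians in a given manifold can be mutually orthogonal in this strong sense. The geometric form of the problem is the packing question discussed in [Sei14], which in the exact setting reads as follows.

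**Question 1.1.** *Given a Liouville domain, is there a bound on the number of pairwise disjoint closed exact Lagrangian submanifolds in it?*

There is considerable evidence for a positive answer. A bound exists on surfaces. It exists for oriented Lagrangians of non-zero Euler characteristic, because their homology classes are independent. In a cotangent bundle, any two closed exact Lagrangians intersect [Abo12, Kra13]. Seidel [Sei14] proved a bound for odd-dimensional spin homology spheres in Liouville manifolds that carry a dilation.

The known large collections either depend on the ambient manifold or leave the Liouville setting. McDuff's domain over a surface of genus $g$ contains $3g-3$ disjoint exact tori [CLMM]. Mak and Ruddat found more than 300 disjoint Lagrangians in a mirror quintic [MR]. Keating, Smith and Wemyss recently found infinitely many disjoint Lagrangian spheres in a compact symplectic six-manifold [KSW, Proposition 6.11]. They separate the spheres by an irrational flux, which exactness rules out. Murphy's exact Lagrangians in overtwisted symplectizations [Mur] have infinitely many disjoint translates, but those manifolds have a concave end.

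We show that the answer to Question 1.1 is negative, even for Weinstein domains.

**Theorem 1.2.** *For every $n\ge 6$ there is a simply connected Weinstein domain $W^{2n}$ with $c_1(W)=0$ that contains infinitely many pairwise disjoint, closed, embedded, exact Lagrangian submanifolds $L_0,L_1,\dots$. Each $L_N$ is diffeomorphic to $S^1\times S^{n-1}$ and has vanishing Maslov class.*

Closed exact Lagrangians have non-zero Floer cohomology. So, although $W$ has finitely many handles, its Fukaya category over any field contains infinitely many mutually orthogonal non-zero objects. They remain orthogonal when equipped with arbitrary local systems.

A change in one chart of the construction produces spheres.

**Theorem 1.3.** *For every $n\ge 6$ there is a Weinstein domain $W'^{\,2n}$ with $c_1(W')=0$ that contains graded Lagrangian spheres $S_0,S_1,\dots$ with the following property. Any two of them meet transversally in exactly two points, and their Floer cohomology has rank two, with generators in degrees $2$ and $n-2$.*

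**Corollary 1.4.** *The spheres $S_N$ are pairwise non-isomorphic in the Fukaya category. The Dehn twists along any two of them generate a free subgroup of rank two in $\pi_0\mathrm{Symp}_c(W')$.*

On a compact surface, by contrast, a family of non-isotopic simple closed curves with bounded pairwise intersections is finite [JMM96].

To explain the proof, consider a triangle of size $N$ that is wrapped many times over a fixed two-torus. We glue two of its sides together, multiply by a sphere, and collapse the sphere along the boundary. This gives $L_N$. All the $L_N$ map locally diffeomorphically onto a single branched manifold $Q$, as curves map to a train track. A function on $L_N$ defines an exact Lagrangian immersion in $T^*Q$. Its double points are the critical points of the differences between overlapping sheets.

The distance between two sheets grows at the edges of their overlap, so one expects it to have a minimum. We arrange that this minimum is always pushed to one particular corner of the overlap. That corner can be recognized from finitely many local data, so a single local model removes the minimum for all pairs of sheets at once. No holomorphic curves enter the proof of Theorem 1.2.

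Encoding an infinite family of patterns by one branched manifold is an idea from dynamics and tiling theory [Wil74, AP98]. Weinstein neighborhoods of branched Lagrangians are familiar from the theory of arboreal skeleta [Nad17, AEN]. Our skeleton has additional singularities, and we construct its neighborhood directly.

### Scope and outlook

- Theorem 1.2 does not settle Question 1.1 for *spheres*, which is the case studied in [Sei14]. The two intersection points in Theorem 1.3 cannot be removed. Their degrees would allow a cancellation when $n=3$, but the corner model does not fit in that dimension.
- The hypothesis $n\ge6$ is used only to have five independent directions available in Sections 3.3 and 4.1. We do not know the answer to Question 1.1 for $2\le n\le5$.

Section 2 gives a criterion for a neighborhood of a branched Lagrangian to embed in a Weinstein domain. Section 3 constructs $Q$ and verifies the criterion. Section 4 separates the sheets and proves Theorem 1.2. Section 5 treats spheres.

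**Standing notation.**

- We fix $n\ge6$ and an orthogonal splitting $\mathbb R^{n-1}=\Pi\oplus\Pi^\perp$ with $\dim\Pi=2$. We write $w=(w_1,w_2)$ accordingly.
- $d_a,d_b\in\Pi$ are unit vectors at angle $\pi/3$.
- $e_\theta$ is the unit vector with argument $\theta$ in a fixed plane in $\Pi^\perp$, and $e_*\in\Pi^\perp$ is a unit vector orthogonal to that plane.
- When two sheets are compared, a tilde refers to the second one.
- Three parameters are chosen in this order: $\Lambda\gg1$, an integer $k\gg1$, and $\epsilon\ll1$. Constants never depend on $N$ or on the pair of sheets.

## 2. Branched cotangent bundles

The goal of this section is Proposition 2.2, which reduces our problem to one about functions.

Let $\mathcal L$ be a closed $n$-manifold, possibly disconnected. Let $\pi:\mathcal L\to Q$ be a surjective local diffeomorphism onto a manifold that need not be Hausdorff. We call a pair $(z,\tilde z)$ *related* if $\pi(z)=\pi(\tilde z)$. Neighborhoods of $z$ and $\tilde z$, which we call *sheets*, are then identified. A *frontier pair* is a limit of related pairs that is not itself related.

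The frontier pairs form a compact set. They are exactly the pairs lying over distinct, non-separated points of $Q$. We assume that the identifications of sheets are restrictions of finitely many local diffeomorphisms that are also defined near the frontier pairs.

A function $G$ on $\mathcal L$ thus has a *difference function* $f=G-\tilde G$ near every related or frontier pair. For smooth $G$, the map
$$\iota_G:\mathcal L\to T^*Q,\qquad z\mapsto(\pi(z),dG_z)$$
is an exact Lagrangian immersion. It is injective if and only if $df\neq0$ at every related pair with $z\ne\tilde z$.

**Definition 2.1.** A *Liouville datum* consists of a Riemannian metric on $Q$, a smooth function $\psi$ on $Q$ with gradient $E$, and a function $G\in C^2(\mathcal L)$, such that:

- **(L1)** $\|\nabla E\|\le\frac12$, and $E\neq0$ at the points of frontier pairs;
- **(L2)** $\chi=G-E(G)$ is smooth and descends to $Q$;
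- **(L3)** $df\ne0$ at every frontier pair.

A *box* is an open set $\Omega\subset Q$ whose preimage is invariant under the backward flow of $E$ and contains no point of a frontier pair.

Given a box and $R,\epsilon_0>0$, let $U\subset T^*Q$ be the image of the open set
$$\{(z,p)\in T^*\mathcal L:\ |p-dG_z|<\epsilon_0\}\ \cup\ \{(z,p):\ \pi(z)\in\Omega,\ |p-dG_z|<R\}.\tag{2.1}$$

**Proposition 2.2.** *For every $R$ and all sufficiently small $\epsilon_0$, the manifold $U$ is Hausdorff and has an exact symplectic embedding into a Weinstein domain $W$ of the same dimension. The vertical Lagrangian distribution of $U$ extends over $W$, and it is orientable if $Q$ is.*

*Proof.* Two non-separated points of $U$ would give a frontier pair with $|df|<2\epsilon_0$. By (L3) and compactness, there are none when $\epsilon_0$ is small.

Consider the primitive $\lambda=\lambda_{\rm can}-d(\langle p,E\rangle+\chi)$ on $T^*Q$. In local coordinates its Liouville field $Z$ is
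$$\dot z=E,\qquad \dot p=p-(dE)^Tp-d\chi .$$
By (L2), the covector $v=p-dG$ on $\mathcal L$ satisfies $\dot v=v-(dE)^Tv$. By (L1), $|v|$ grows at exponential rate at least $\frac12$. Hence the backward flow preserves $U$ and contracts it uniformly to the compact invariant set $B=\iota_G(\mathcal L)$.

A uniformly asymptotically stable compact invariant set has a smooth Lyapunov function [Wi69]. A small sublevel set of this function is a compact neighborhood $W_0\subset U$ of $B$ with $Z$ pointing outward along its boundary. The backward flow carries $U$ into $W_0$ in bounded time. It therefore defines a $\lambda$-preserving embedding of $U$ into a compact part of the completion of $W_0$. The flow preserves the vertical distribution, so this distribution extends.

It remains to make $W_0$ Weinstein. The zeros of $E$ stay away from the non-separated points of $Q$, so a small perturbation of $\psi$ supported near them is Morse. Use the perturbed $\psi$ and $E$ in the formula for $\lambda$. This changes $\lambda$ by an exact form, and $Z$ remains transverse to $\partial W_0$.

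Over each critical point $c$ of $\psi$ there is a unique zero $(c,p_c)$ of $Z$. Let $\kappa_c$ be a bump function in a chart centered at $c$, and put
$$\Phi=\psi+t\sum_c\kappa_c(z)\,|p-p_c|^2 .$$
Where $\kappa_c=1$ we have
$$Z(\Phi)\ge C^{-1}|z|^2+t\big(C^{-1}|p-p_c|^2-C|z|\,|p-p_c|\big).$$
Away from these regions, $E(\psi)$ is bounded below by a positive constant. For small $t>0$, therefore, $\Phi$ is Morse on $W_0$ and $Z$ is gradient-like for it.

In a collar of $\partial W_0$, add a rapidly increasing function of the flow coordinate and then cut off $\Phi$. This makes the boundary a regular level set. Exact changes of the Liouville form of this kind do not alter the completion up to exact symplectomorphism [CE12, Proposition 11.8]. We take $W$ to be a large sublevel set of the completion. $\square$

## 3. The skeleton

In this section we construct $Q$ and a Liouville datum on it.

### 3.1. The set up

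Consider the surface
$$\mathcal C=([1,\infty)\times\mathbb R)\,/\,(r,s)\sim(r,s+r).$$
We call the circles $\{r=\text{const}\}$ *rows* and the ray $\{s=0\}$ the *seam*. Off the seam we take $0<s<r$ and use the coordinates $x=r-s$ and $y=s$. Near the seam we use the small signed value of $s$, which is $y$ on one side and $-x$ on the other.

Put $r_N=100N+50$ for $N\ge0$. Choose a function $\rho_N$ on $[1,r_N+5]$ that is positive in the interior, equals $1$ on $[2,r_N+4]$, and is monotone on the two remaining intervals. We require $\rho_N^2$ to be smooth, equal to $r-1$ near $1$, and equal to $r_N+5-r$ near $r_N+5$. The two end profiles are the same for all $N$. Set
$$L_N=\{(r,s,w)\in\mathcal C\times\mathbb R^{n-1}:\ r\le r_N+5,\ |w|=\rho_N(r)\}\ \cong\ S^1\times S^{n-1}.$$

The *walls* are the lines $x\equiv10$, $y\equiv10$ and $r\equiv50$ modulo $100$. Near a wall we use the corresponding defining function
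$$\xi=10-x,\qquad\eta=10-y,\qquad\zeta=r-50,$$
reduced modulo $100$ so that it vanishes on that wall.

At the seam, each $\xi$-wall continues as an $\eta$-wall. We smooth the junction by using the defining function $\ell=10-r+\langle s\rangle$ on $|s|\le1$, again modulo $100$. Here $\langle s\rangle$ is a smoothing of $|s|$ that agrees with it for $|s|\ge\frac12$.

A wall is *active* on $L_N$ if it is $x=10$, $y=10$, the junction of these two, or $r=r_N$.

### 3.2. The branched manifold

Divide $\mathcal C$ into three regions.

- The *bulk* is $\{x>9,\ y>9\}$.
- The *tip* is $\{x\le9,\ y\le9\}$, with its boundary replaced by $\{\ell=1\}$ near the seam.
- The *strip* is the rest. It is a neighborhood $|s|\le9$ of the remaining part of the seam.

Declare two points of $\bigsqcup_N L_N$ to be related if they have the same $w$, if both or neither satisfy $r\ge r_N+1$ (each for its own $N$), and if one of the following holds:

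1. both lie over the bulk, and their coordinates $(x,y)$ agree modulo $100$;
2. both lie over the strip, they have the same $s$, and their values of $r$ agree modulo $100$;
3. both lie over the same point of the tip.

This is an equivalence relation. If two points are related, the corresponding translation also relates all nearby points. The quotient $Q$ is therefore an oriented non-Hausdorff manifold.

In words, two sheets stay identified until they reach the level $1$ of the defining function of a wall that is active on exactly one of them. The frontier pairs occur at these levels. Every local configuration of active walls already occurs on $\mathcal L=L_0\sqcup\dots\sqcup L_3$, and we apply Section 2 to this $\mathcal L$.

Choose a metric on $\mathcal C$ that is invariant under the translations above and has the following form.

- The defining function of each wall has unit gradient where its absolute value is at most $3$.
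- The metric is $d\xi^2+d\eta^2$, $d\xi^2+d\zeta^2$ or $d\eta^2+d\zeta^2$ in the squares of half-width $6$ around the crossings of walls.
- The metric is $d\ell^2+ds^2$ near the junctions.

To obtain it, choose it first on the torus $\mathbb R^2/100\mathbb Z^2$, then extend it periodically over the strip, and then over the tip. Give $L_N$ the induced metric.

Let $\beta$ be a smooth function supported in $(-3,3)$ with $\beta'(t)=t$ on $[-2,2]$. Put $\psi=\frac1k\sum\beta(t)$, where $t$ runs over the defining functions of all walls. Its gradient $E$ satisfies
$$E(t)=t/k\quad\text{for }|t|\le2,\qquad E(w)=0.\tag{3.1}$$
The second equation holds because the gradient on $\mathcal C$ is tangent to the rows wherever $\rho_N$ is non-constant. Condition (L1) holds for large $k$.

### 3.3. The corner model

Let $q$ be the function $q(t)=\max(t,0)^k$. Later we will replace it by a smoothing. Let $\kappa$ be a cut-off function with values in $[0,1]$ that equals $1$ for $t\le3$ and $0$ for $t\ge4$. Our function will have the form
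$$G=\langle F,w\rangle+u,\qquad F\in\mathbb R^{n-1}.$$

We call a crossing of a $\xi$-wall and a $\zeta$-wall a *corner*. Away from the corners we set $u=0$ and
$$F=\sum_{\text{active walls}}\kappa(t)\,q(t)\,\mathbf v.\tag{3.2}$$
Here $\mathbf v=e_0$ for $t=\xi$, $\mathbf v=d_b$ for $t=\eta$, and $\mathbf v=-e_0$ for $t=\zeta$. On the junction, $\mathbf v$ is a convex combination of $e_0$ and $d_b$ that depends only on $s$.

At a corner there are four types of sheet, denoted $a_0,a_1,b_0,b_1$. The letter is $a$ if the $\xi$-wall is active, and the subscript is $1$ if the $\zeta$-wall is active. Put $X=q(\xi)$ and $T=q(\zeta)$. We modify (3.2) in the quadrant $X,T>0$, using two auxiliary functions.

The first is a smooth angle $\alpha=\alpha(X/T)\in[0,\pi]$ with these properties:

- $\alpha=0$ on $[3,\infty)$, and $\alpha$ is non-increasing on $[2,3]$;
- $\alpha=\pi$ on $[0,\frac14]\cup[\frac34,2]$;
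- $\alpha(\frac12)<\pi$, but $\alpha$ is so $C^1$-close to $\pi$ on $[\frac14,\frac34]$ that $\partial_X|Te_0+Xe_\alpha|^2<0$ there.

The second is a smooth function $\tau_0:\Pi\to[0,\pi]$. It equals $0$ within distance $\frac14$ of $\pm d_a$, and equals $\pi$ within distance $\frac14$ of $\pm d_b$. With $\tau=\kappa(\zeta)\tau_0(w_1)$, set
$$D=X\Big(\cos\tfrac\alpha2\;e_{\alpha/2}+\sin\tfrac\alpha2\,\big(\cos\tau\;e_{(\alpha-\pi)/2}+\sin\tau\;e_*\big)\Big).$$
Thus $D$ is obtained by rotating $Xe_0$ through the angle $\tau$ about the bisector of $e_0$ and $e_\alpha$. It equals $Xe_0$ if $\tau=0$ or $\alpha=0$, and it equals $Xe_\alpha$ if $\tau=\pi$. Define
$$\begin{aligned}
F_{b_0}&=0,&\qquad F_{a_1}&=\kappa(\xi)Xe_0-\kappa(\zeta)Te_0,\\
F_{a_0}&=\kappa(\xi)D,& F_{b_1}&=\kappa(\xi)(D-Xe_\alpha)-\kappa(\zeta)Te_0 .
\end{aligned}\tag{3.3}$$

These formulas agree with (3.2) when $X\ge3T$, when $X=0$, and when $\xi\ge4$. For subscript $0$ they also agree with it when $\zeta\ge4$. For subscript $1$ we use them up to the end $\zeta=5$ of the sheet.

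**Lemma 3.1.** *Suppose that $X,T>0$ and $\xi\le3$. In (2) and (3), suppose also that $\zeta\le3$.*

1. *$|F_{a_0}-F_{b_0}|=|F_{a_1}-F_{b_1}|=X$.*
2. *$F_{a_1}-F_{b_0}=(X-T)e_0$ and $F_{a_0}-F_{b_1}=Te_0+Xe_\alpha$. Each vanishes only for $X=T$.*
3. *The vectors $H_a=F_{a_0}-F_{a_1}$ and $H_b=F_{b_0}-F_{b_1}$ never vanish. Both equal $Te_0$ for $X\ge3T$. Moreover $H_a=Te_0$ if $\tau=0$, and $H_b=Te_0$ if $\tau=\pi$.*

*Proof.* The vector $F_{a_1}-F_{b_1}=Xe_0+Xe_\alpha-D$ is the reflection of $D$ in the bisector, which gives (1). Part (2) is immediate.

For (3), we have $H_a=D+(T-X)e_0$ and $H_b=Te_0+Xe_\alpha-D$. This gives the stated equalities. If $\alpha>0$ and $0<\tau<\pi$, both vectors have a non-zero $e_*$-component. The only remaining value is $(T-X)e_0+Xe_\alpha$. It could vanish only if $\alpha=\pi$ and $T=2X$, which is excluded by $\alpha(\frac12)<\pi$. $\square$

Finally we define $u$. Choose a smooth odd function $\Upsilon$ supported in $[-\frac1{10},\frac1{10}]$ with
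$$|\Upsilon|\le\tfrac1{100},\qquad\Upsilon'(0)=2,\qquad\Upsilon'\ge-\tfrac12 .$$
On $t>0$ we let it rise strictly concavely to its maximum and then decrease to $0$. Then $\Upsilon(t)-t\Upsilon'(t)\ge0$ for $t>0$, with strict inequality where $\Upsilon'(t)>0$.

Put $\sigma=X+T$ and $v=X-T$. Let $u=0$ on the sheets $b_0,b_1$, and let
$$u=\kappa(\xi)\kappa(\zeta)\,m(\sigma)\,\sigma\,\Upsilon(v/\sigma)\quad\text{on the sheets }a_0,a_1.\tag{3.4}$$
For the moment $m\equiv1$. Denote the resulting function $\langle F,w\rangle+u$ by $G^c$.

### 3.4. The Liouville datum

**Proposition 3.2.** *For large $k$, the metric, $\psi$ and $G^c$ form a Liouville datum. For $0<c<1$, the set $\Omega=\{|\xi|<c,\ |\zeta|<c\}$ is a box.*

*Proof.* The function $G^c$ is of class $C^{k-1}$. We claim that every difference function satisfies
$$E(f)=f.\tag{3.5}$$
Away from the corners this follows from (3.1) and (3.2). At a corner there are three regions to check.

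- For $\xi,\zeta\le2$, the function $f$ is homogeneous of degree one in $(X,T)$, and $E(X)=X$, $E(T)=T$.
- For $\zeta\ge2$, related sheets have the same subscript. If their letters differ, then $\xi\le1$, so $\alpha=\pi$ and $u=0$. Thus $f$ is $X$ times a function of $(\zeta,w)$, and this function does not depend on $\zeta$ where $E(\zeta)\ne0$.
- For $\xi\ge2$, related sheets have the same letter. If their subscripts differ, then $\zeta\le1$, so $\alpha=0$ and $f=\pm T\langle e_0,w\rangle$.

This proves (3.5), so $\chi=G^c-E(G^c)$ descends to $Q$. The function $G^c$ fails to be smooth only along walls. The same computation shows that its non-smooth terms are annihilated by $1-E$ near those walls. This proves (L2).

By (3.5), a critical point of $f$ at a frontier pair has $f=0$. Suppose first that $f=\langle F-\tilde F,w\rangle$ near the point. Some wall is active on just one sheet and has $q=1$ there. So $F-\tilde F\neq0$, by (3.2) and Lemma 3.1; the zeros in Lemma 3.1(2) lie in the support of $u$.

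If $F-\tilde F$ is independent of $w$, then a critical point has $w\neq0$ parallel to it, so $f\ne0$. Otherwise $F-\tilde F$ lies in $\Pi^\perp$ and depends on $w$ only through $w_1$. Varying $w_2$ then shows that $w_2$ is non-zero and parallel to it, so again $f\neq0$.

It remains to consider sheets with different letters on the support of $u$. If their subscripts agree, Lemma 3.1(1) shows that the critical values in $w$ are $\pm X+u\neq0$. If their subscripts differ, then
$$f=\pm v\langle e_0,w\rangle+\sigma\Upsilon(v/\sigma).$$
At $v=0$ we have $\partial_vf\ge1$. For $v\ne0$, a critical point has $w=\pm e_0$, and hence $\Upsilon'(t)=1$ at $t=v/\sigma$. But then $\partial_\sigma f=\Upsilon(t)-t\Upsilon'(t)\ne0$. This proves (L3).

The claim about $\Omega$ follows from (3.1). $\square$

## 4. Separating the sheets

We now perturb $G^c$, simultaneously on all the $L_N$, to a smooth function whose difference functions have no critical points.

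### 4.1. The perturbation

We make three changes.

First, replace $q$ by $q_0^k$. Here $q_0$ is smooth and convex, vanishes for $t\le-\epsilon$, equals $e^{-1/(t+\epsilon)}$ just to the right of $-\epsilon$, and equals $t$ for $t\ge\epsilon$. The flatness of $q_0$ makes (3.2) and (3.3) smooth. Convexity, together with $k\ge3$, gives
$$q/q'\le3/k\ \text{ on }(-\epsilon,2],\qquad\qquad X\ge2T>0\ \Longrightarrow\ q'(\zeta)\le\tfrac23\,q'(\xi).\tag{4.1}$$

Second, in (3.4) take a smooth $m$ with $m=0$ for $\sigma\le\frac14$, $m=1$ for $\sigma\ge\frac12$, and $0\le m'\le8$.

Third, add a small $\Pi$-valued term $\epsilon\varphi_N$ to $F$. To define it, choose smooth non-decreasing functions $\kappa_1,\kappa_2,\kappa_3$ that rise from $0$ to $1$ over $[15,20]$, $[25,30]$ and $[1,21]$ respectively, with $\kappa_3'>0$ on $(1,21)$. Choose a smooth $g$ with $g(y)=y$ for $y\le21$, with $0<g'\le1$, and with $g<25$. Let $\mathbf d$ be the unit vector obtained by rotating $d_a$ towards $d_b$ through the angle $\frac\pi3\kappa_1(x)\kappa_1(y)$. Put
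$$\begin{aligned}
\varphi_N&=\nu_N(r)\,\mathbf d+\mu\,d_b,\\
\nu_N(r)&=e^{-\Lambda(r-60)}+\frac r{r_N}\,e^{-\Lambda(r_N+100)},\\
\mu&=\kappa_2(r)\Big(\kappa_3(y)\,e^{-\Lambda y}+\kappa_3(x)\,e^{-\Lambda(r+g(y))}\Big).
\end{aligned}$$
On both sides of the seam we have $\mathbf d=d_a$ and $\mu=\kappa_2(r)e^{-\Lambda(r+s)}$, so $\varphi_N$ is smooth. With the new $q$ and $m$, define the smooth function
$$G^\epsilon=\langle F+\epsilon\varphi_N,w\rangle+u\quad\text{on }L_N .$$

Consider a related pair of distinct points. We call it *aligned* if the two points lie over the same point of $\mathcal C$. Order an aligned pair so that $N<\tilde N$. Order any other pair so that $(y,r)<(\tilde y,\tilde r)$ lexicographically; over the strip this just means $r<\tilde r$. Write
$$f=\langle\delta,w_1\rangle+\langle H,w_2\rangle+u-\tilde u,\qquad\delta\in\Pi,\quad H\in\Pi^\perp .$$

Let $\partial_r$ denote the derivative at fixed $x$ in the bulk and at fixed $s$ in the strip. A dot denotes the derivative $\partial_x-\partial_y$ along the rows. At a corner, these two derivatives are $\partial_\zeta$ and $-\partial_\xi$.

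**Lemma 4.1.** *For large $\Lambda$, every non-aligned pair has $\delta\ne0$ and satisfies the following.*

1. *$\partial_r|\delta|<0$.*
2. *Where $|\zeta|\le1$, the derivative of $|\delta|$ along the rows is positive.*
3. *At a corner, for $|\xi|\le2$ and $|\zeta|\le1$,*
$$|d\delta|\le C\Lambda|\delta|,\qquad\partial_\zeta|\delta|\le-|\delta|,\qquad0<-\partial_\xi|\delta|\le-\tfrac54\,\partial_\zeta|\delta| .$$
4. *In the same region, $\delta/|\delta|=d_b$ if both letters are $b$. If both letters are $a$, then $\delta/|\delta|$ is within $\frac18$ of $d_a$.*

*Proof.* In this proof, constants are independent of $\Lambda$. The $\Pi$-component of $F-\tilde F$ is $Yd_b$, and $Y\ge0$ by our ordering. We have $\partial_rY\le0$. Near a $\zeta$-wall we also have $\dot Y\ge0$, and $Y=0$ there for $y\ge11$. We write
$$\delta=A\,\mathbf d+(B+Y)\,d_b-\mathcal E,\qquad A=\epsilon\nu_N(r),$$
with $B$ and $\mathcal E$ chosen according to three cases.

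*Case I: $r\le30$.* Then $\tilde r\ge r+100$. Take $B=0$. The remainder satisfies $|\mathcal E|+|d\mathcal E|\le C\Lambda e^{-30\Lambda}A$.

*Case II: $r>30$ and $y<\tilde y$.* Then $y\ge9$ and $\tilde r\ge\tilde y\ge y+100$. Take $B=\epsilon\mu$ and $\mathcal E=\epsilon\tilde\varphi$. The function $B$ is comparable to $\epsilon e^{-\Lambda y}$, and
$$|\mathcal E|+|d\mathcal E|\le C\Lambda e^{-40\Lambda}B,\qquad\dot B\ge C^{-1}\Lambda B.$$

*Case III: $r>30$ and $y=\tilde y$.* Then $x\ge9$ and $\tilde x\ge x+100$, and the first summands of $\mu$ and $\tilde\mu$ cancel. Take
$$B=\epsilon(\mu-\tilde\mu)=\epsilon\,e^{-\Lambda(r+g(y))}\big(\kappa_3(x)-e^{-\Lambda(\tilde r-r)}\big),\qquad\mathcal E=\epsilon\,\tilde\nu\,\tilde{\mathbf d}.$$
Then
$$|\mathcal E|+|d\mathcal E|\le C\Lambda e^{-15\Lambda}B,\qquad\dot B\ge\big(\Lambda g'(y)+\kappa_3'(x)\big)B>0 .$$
Moreover $\dot{\mathcal E}=0$ unless $y\in[15,20]$.

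In every case $\mathcal E$ is exponentially small compared with $A+B$. Since $\langle\mathbf d,d_b\rangle\ge\frac12$, both $\langle\delta,\mathbf d\rangle$ and $\langle\delta,d_b\rangle$ are at least $\frac13(A+B+Y)$. In particular $\delta\ne0$. We also have
$$\partial_rA\le-(\Lambda-C)A,\qquad\partial_rB\le-(\Lambda-C)B,\qquad|\partial_r\mathbf d|\le C .$$
This proves (1). Where $Y$ vanishes identically, it gives
$$\partial_r|\delta|\le-(\Lambda-C)|\delta|.\tag{4.2}$$

For (2), note that $r\ge49$ and $\dot A=0$. Therefore
$$\langle\delta,\dot\delta\rangle=(\dot B+\dot Y)\langle\delta,d_b\rangle+A(B+Y)\langle\dot{\mathbf d},d_b\rangle-A\langle\dot{\mathbf d},\mathcal E\rangle-\langle\delta,\dot{\mathcal E}\rangle .$$
The vector $\dot{\mathbf d}$ vanishes outside the two disjoint zones $x\in[15,20]$ and $y\in[15,20]$. In both zones $Y=0$.

- Outside the zones, the two middle terms vanish. The last term is zero in Case III, and it is dominated by the first term in Case II.
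- For $x\in[15,20]$, the second term is non-negative, and $\dot B\ge B/C$. So the first term dominates the last two.
- For $y\in[15,20]$, we have $\dot B\ge\Lambda B/C$. So the first term dominates the other three.

This proves (2).

At a corner, $Y=0$ and $\mathbf d$ is constant. There $\dot B\le(\Lambda+C)B$, so $-\partial_\xi|\delta|\le(\Lambda+C)|\delta|$. Together with (2) and (4.2), this proves (3).

A sheet with letter $b$ has $x,y\ge20$, so its $\varphi$ is a multiple of $d_b$. A sheet with letter $a$ has $x\le12$, so $\mathbf d=d_a$ and $\mu\le2e^{-48\Lambda}\nu_N$. This proves (4). $\square$

From now on $\Lambda$ is fixed, and constants may depend on it. For an aligned pair,
$$\delta=c_{N,\tilde N}\;r\,\mathbf d\quad\text{with a constant }c_{N,\tilde N}>0.\tag{4.3}$$
Thus $|\delta|$ increases with $r$. Part (4) of Lemma 4.1 and the bound $|d\delta|\le C|\delta|$ hold for aligned pairs as well. For all pairs, $|\delta|+|d\delta|\le C\epsilon$ near the corners.

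### 4.2. Overall strategy

We will prove the following.

**Proposition 4.2.** *For large $k$ and then small $\epsilon$, the difference function of $G^\epsilon$ has no critical point at any related pair of distinct points of $\bigsqcup_NL_N$.*

The basic tool is the following reduction to the base.

**Lemma 4.3.** *Suppose that $|H|$ is independent of $w$. Then a critical point of $f$ has $\rho>0$, and it lies over a critical point of one of the two functions*
$$\pm\rho\sqrt{|\delta|^2+|H|^2}+u-\tilde u .$$

*Proof.* If $H$ is independent of $w$, this follows by taking the critical points in $w$, since $\delta\ne0$. Where $H$ depends on $w_1$, we have $\rho=1$. If $H\ne0$ there, we rotate $w_2$ by a local family of rotations, depending on $w_1$ and the base point, that makes the direction of $H$ constant. This reduces the claim to the first case. By Lemma 3.1, a $w_1$-dependent $H$ vanishes only where it vanishes to first order, and there it can be ignored. $\square$

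Where $X$ or $T$ vanishes, it vanishes to first order. To compute $df$ at such a point, we may set that function identically to zero. We divide the related pairs into four types.

- **Type (A):** there is no $\zeta$-wall with $T>0$ that is active on exactly one sheet.
- **Type (B):** there is such a wall, and $H=\pm Te_0$ to first order. This covers all points outside the corner quadrants. It also covers equal letters with $X\ge3T$.
- **Type (C):** there is such a wall, the letters are equal, and $0<X\le3T$.
- **Type (D):** there is such a wall, the letters differ, and $X>0$.

In Types (B), (C) and (D) we have $|\zeta|\le1$ and $\rho=1$. Aligned pairs always have equal letters.

### 4.3. The four types

**Lemma 4.4 (Types (A) and (B)).** *There is no critical point of Type (A) or (B).*

*Proof.* For an aligned pair, $|H|$ is $0$ or $T$, we have $u=\tilde u$, and $\rho$ is non-decreasing in $r$. By (4.3), the function $\rho\sqrt{|\delta|^2+|H|^2}$ has positive $r$-derivative. Lemma 4.3 applies.

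Now consider a non-aligned pair. In Type (B) we have $u=\tilde u$, and $T$ is constant along the rows. The claim follows from Lemmas 4.1(2) and 4.3.

In Type (A), Lemma 3.1(1) shows that $|H|$ is $0$ or $X$. On the junction it is instead $q(\ell)$ times a function of $s$. In each case $\partial_r|H|\le0$. Also $\partial_r\rho\le0$, because the pair does not lie over the tip. Outside the support of $u-\tilde u$, the claim therefore follows from Lemmas 4.1(1) and 4.3.

On that support we have $\sigma\ge\frac14$ and $|H|=X\ge0.45\,\sigma$. Apply the vector field
$$V=X\partial_X+T\partial_T$$
to the functions in Lemma 4.3. The square root contributes $\pm X+O(\epsilon)$, whereas $|V(u)|\le0.05\,\sigma$. So there is no critical point when $\epsilon$ is small. $\square$

In Type (C), the length of $H$ depends on $w$. We show that the direction of $\delta$ selects the value of $\tau$ for which $|H|=T$.

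**Lemma 4.5 (Type (C)).** *For large $k$ there is no critical point of Type (C).*

*Proof.* Here $u=\tilde u$, and $H$ is $\pm H_a$ or $\pm H_b$. It is homogeneous of degree one in $(X,T)$, so $V|H|=|H|$. By Lemma 3.1(3) and compactness of the range $0\le X/T\le3$, we have $|\nabla_{w_1}H|\le C|H|$. By (4.1) and Lemma 4.1(3), we have $|V\delta|\le C|\delta|/k$. These constants are independent of $k$.

Consider a critical point and put $t=|w_2|$. As $H\ne0$, varying $w_2$ shows that $t>0$ and that $w_2$ is parallel to $H$. We thus obtain a critical point of
$$\langle\delta,w_1\rangle\pm t\,|H|,\qquad t=\sqrt{1-|w_1|^2}.$$
Differentiating along $V$ gives
$$t\,|H|\le C|\delta|/k.\tag{4.4}$$
Differentiating in $w_1$ and using (4.4) gives
$$\frac{|H|}t\,w_1=\pm\delta+O(|\delta|/k).\tag{4.5}$$
By (4.5), $|H|/t\ge|\delta|/2$ for large $k$. Dividing (4.4) by this inequality gives $t^2\le C/k$. So $w_1$ is nearly a unit vector, and (4.5) yields $w_1=\pm\delta/|\delta|+O(1/k)$.

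By Lemma 4.1(4), near the critical point we have $\tau\equiv0$ if the letters are $a$, and $\tau\equiv\pi$ if they are $b$. In both cases Lemma 3.1(3) gives $H=\pm Te_0$ near that point. The point is therefore of Type (B), which contradicts Lemma 4.4. $\square$

**Lemma 4.6 (Type (D)).** *For small $\epsilon$ there is no critical point of Type (D).*

*Proof.* The pair is non-aligned. By Lemma 3.1(2), $H$ is independent of $w$, and $h=|H|^2$ is one of
$$(X-T)^2,\qquad X^2+T^2+2XT\cos\alpha .$$

We first work outside the support of $u-\tilde u$. If $X\le T$, then $\partial_\xi h\le0$ by the choice of $\alpha$. Hence $\partial_\xi(|\delta|^2+h)<0$ by Lemma 4.1(3).

If $X\ge T$, we claim that $\partial_\zeta h\le\frac23\partial_\xi h$. This is clear where $h=(X-T)^2$. Otherwise $X\ge2T$, and $\cos\alpha$ is non-decreasing in $X/T$. Then
$$\partial_Th\le2(T+X\cos\alpha)\le2(X+T\cos\alpha)\le\partial_Xh,\qquad\partial_Xh>0,$$
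and the claim follows from (4.1). By Lemma 4.1(3), the derivative of $|\delta|^2+h$ along $\partial_\zeta-\frac23\partial_\xi$ is negative. Lemma 4.3 now excludes critical points outside the support.

On the support, $(v,\sigma)$ are smooth coordinates ranging over a compact set, and $h=v^2$. Let $u$ denote the function (3.4), and put $\Delta=\sqrt{|\delta|^2+v^2}$. We must show that $\Delta\pm u$ has no critical point. By Lemma 4.1(3), there are constants depending on $k$ but not on $\epsilon$ such that
$$\partial_\sigma|\delta|\le-|\delta|/C,\qquad\big|\partial_v|\delta|\big|\le C|\delta| .$$
These bounds are unchanged by $v\mapsto-v$, and $u$ is odd in $v$. So it suffices to treat $\Delta+u$.

The derivative $\partial_\sigma u$ is non-positive for $v\le0$, and $|\partial_\sigma u|\le C|v|$. At a critical point, the $\sigma$-equation gives
$$\partial_\sigma u\ge|\delta|^2/(C\Delta)>0 .$$
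Hence $v\ge|\delta|^2/(C\Delta)$. This implies $v/\Delta\ge c_0$ for a constant $c_0>0$ independent of $\epsilon$. The $v$-equation reads
$$v/\Delta+m(\sigma)\,\Upsilon'(v/\sigma)=O(\epsilon).\tag{4.6}$$
For small $\epsilon$ it forces $\Upsilon'(v/\sigma)<0$, so $v$ is bounded away from $0$. Then $v/\Delta=1+O(\epsilon)$. This contradicts (4.6), because $m\Upsilon'\ge-\frac12$. $\square$

Lemmas 4.4, 4.5 and 4.6 prove Proposition 4.2.

### 4.4. Concluding the proof of Theorem 1.2

Fix $k$ large enough for Propositions 3.2 and 4.2. Take the box $\Omega$ of Proposition 3.2 with $2^{-1/k}<c<1$. The change in $m$ affects $u$ only over $\Omega$.

Consequently, as $\epsilon\to0$, the differentials $dG^\epsilon$ stay bounded over $\Omega$ and converge to $dG^c$ outside it. Both statements are uniform in $N$. Indeed, the $\varphi_N$ are uniformly $C^1$-bounded, and every germ of $G^c$ already occurs on $\mathcal L$.

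Choose $R$ large and let $U$ be as in Proposition 2.2. For small $\epsilon$, all the exact Lagrangian immersions $\iota_{G^\epsilon}:L_N\to T^*Q$ take values in $U$. By Proposition 4.2 they are embeddings with pairwise disjoint images. Proposition 2.2 places them in a Weinstein domain $W$.

The oriented vertical distribution trivializes the canonical bundle of $W$. Each $L_N$ is transverse to this distribution, so its Maslov class vanishes. Finally, kill $\pi_1(W)$ by attaching subcritical Weinstein $2$-handles, framed so that the trivialization extends. $\square$

## 5. Lagrangian spheres

In this section we change the tip and leave the rest of the construction untouched.

*Proof of Theorem 1.3.* Replace the annulus $\{r\le2\}\subset\mathcal C$ by a disc with coordinate $z$, on which $r=1+|z|^2$. Take $\rho_N=1$ there. The manifold $L_N$ becomes the smoothed boundary $S_N$ of $D^2\times D^{n-1}$, which is a standard sphere.

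On the new disc we have $F=0$, $u=0$, $\psi=0$ and $\varphi_N=\nu_N(r)d_a$. All related pairs over it are aligned. So Section 3 applies without change, and Section 4 applies outside the disc. We obtain Lagrangian spheres in a Weinstein domain $W'$, graded by the vertical distribution.

Over the disc, the difference function of $S_N$ and $S_{\tilde N}$ is
$$f=c_{N,\tilde N}\,(1+|z|^2)\,\langle d_a,w\rangle,\qquad w\in S^{n-2}.$$
It has exactly two critical points, at $z=0$ and $w=\mp d_a$. They are non-degenerate, of Morse index $2$ and $n-2$. For graphs of differentials, the Floer degree is the Morse index. Since $n\ge6$, the two degrees differ by at least $2$, so the Floer differential vanishes. $\square$

*Proof of Corollary 1.4.* All morphisms between two different spheres, in either direction, have positive degree. No composition of them can be a unit, so the spheres are not isomorphic, even after forgetting the grading.

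Keating [Kea14, Theorem 1.1] considers two Lagrangian spheres of dimension at least two in a Liouville domain. She proves that if they are not quasi-isomorphic and their Floer cohomology over $\mathbb Z/2$ has rank at least two, then their Dehn twists generate a free group of rank two. This applies to any two of the $S_N$. $\square$
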